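\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\src}[1]{[\![#1]\!]}

\begin{document}

\title[Boltzmann flow past an obstacle]{Steady solutions to the Boltzmann equation for flows past a thin obstacle at arbitrary Mach number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct steady solutions to the Boltzmann equation outside a convex obstacle with diffuse reflection. Neither the velocity at infinity nor the temperature difference between the wall and the incoming gas is small. The obstacle is thin compared with the mean free path, and in three dimensions it may have any length. All Mach numbers are allowed in three dimensions, and all except $0$ and $1$ in two dimensions. The classical theorem of Ukai and Asano requires a small Mach number and at least three dimensions. Our solutions are nonnegative and locally unique, they approach the free molecular flow near the body, and they exist for hard and soft cutoff potentials with $-3<\gamma\le1$. Following an idea of Duan and Sakamoto, we take a norm in space first and a weighted supremum in velocity afterwards. In such a norm the order-one disturbance caused by the obstacle is small. The proof combines a resolvent estimate that locates the wake and the Mach cone in frequency space with a separate treatment of the molecules coming from the body and its neighbourhood.
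\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Setting of problem}
Let $d\in\{2,3\}$, and let $\cO\subset\R^d$ be a bounded open convex set with $C^1$ boundary and outward unit normal $n$. A gas fills $D=\R^d\setminus\cO$. The molecular velocity $v$ ranges over $\R^3$ and we put $\bar v=(v_1,\dots,v_d)$, so that $d=2$ describes the flow past an infinite cylinder. We study the problem
\begin{equation}\label{BE}
\left\{\begin{aligned}
&\bar v\cdot\nabla_xF=Q(F,F), && (x,v)\in D\times\R^3,\\
&F(x,v)=M_w(x,v)\,j[F](x), && x\in\partial\cO,\ \bar v\cdot n>0,\\
&F(x,v)\to M(v):=(2\pi)^{-3/2}e^{-|v-U|^2/2}, && |x|\to\infty .
\end{aligned}\right.
\end{equation}
Here $U\in\R^3$ is the velocity at infinity. The sound speed is $c_s=\sqrt{5/3}$, and the Mach number is $|\bar U|/c_s$. The wall Maxwellian and the incident flux are
\[
M_w(x,v)=\frac{e^{-|v|^2/(2T_w(x))}}{2\pi T_w(x)^2},\qquad
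j[F](x)=\int_{\bar v\cdot n<0}F(x,v)\,|\bar v\cdot n|\,dv,
\]
where $T_w:\partial\cO\to[T_-,T_+]$ is a Borel function and $0<T_-\le T_+<\infty$.

The collision operator is $Q(F,G)=Q^+(F,G)-\nu[F]\,G$, where
\[
Q^+(F,G)=\iint_{\R^3\times\mathbb S^2}B\,F(v_*')G(v')\,d\omega dv_*,\qquad
\nu[F]=\iint_{\R^3\times\mathbb S^2}B\,F(v_*)\,d\omega dv_*,
\]
with $v'=v-((v-v_*)\cdot\omega)\omega$ and $v_*'=v+v_*-v'$. We assume
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma\, b_0\Big(\omega\cdot\frac{v-v_*}{|v-v_*|}\Big),\qquad -3<\gamma\le1,
\end{equation}
where $b_0$ is even and $0<b_0(z)\le C|z|$ for $z\neq0$. Hard spheres are included.

Lengths in \eqref{BE} are measured in mean free paths. Write $x_\perp=(x_1,x_2)$ and $v_\perp=(v_1,v_2)$. Our only smallness assumption is that the obstacle is thin:
\begin{equation}\label{thin}
\cO\subset\{|x_\perp|<\eps\},\qquad\text{and in addition }\ \cO\subset\{|x_3|<\ell\}\ \text{ if } d=3.
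\end{equation}
Thus $1/\eps$ is the Knudsen number based on the thickness, while $\ell$ is arbitrary.

\subsection{Main results}
By a \emph{mild solution} we mean a Borel function $F$ on $D\times\R^3$, bounded by a Gaussian in $v$ uniformly in $x$, which satisfies the boundary condition on $\partial\cO$ at every point and obeys
\[
F(x+t\bar v,v)-F(x,v)=\int_0^tQ(F,F)(x+s\bar v,v)\,ds
\]
whenever the segment $[x,x+t\bar v]$ lies in $D$.

Set $w_\vartheta(v)=e^{-\vartheta|v-U|^2}$. Fix $\theta$ with $0<3\theta<\min\{1/4,1/(2T_+)\}$, and let $W_k=w_{k\theta}$ for $k=1,2,3$. Then $M+M_w\le CW_3$. Our basic norm is
\[
\|f\|_{3,1}=\sup_{v}\,W_1(v)^{-1}\|f(\cdot,v)\|_{L^{3,\infty}_x},
\]
where $L^{3,\infty}$ is the weak Lebesgue space.

For $x\in D$ define
\[
t_b=\inf\{t>0:x-t\bar v\in\cO\},\qquad \cB=\{(x,v):t_b<\infty\},\qquad x_b=x-t_b\bar v .
\]
The \emph{free molecular flow} $F_{\rm fm}$ equals $M_w(x_b,v)j[M](x_b)$ on $\cB$ and $M(v)$ elsewhere. We compare $F$ with it in the \emph{near zone}
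\[
\cN=\{|x_\perp|\le\sqrt\eps\}\ \ (d=2),\qquad \cN=\{|x_\perp|\le\sqrt\eps,\ |x_3|\le\ell+1\}\ \ (d=3).
\]

\begin{thm}\label{thm3}
Assume $d=3$ and \eqref{kernel}. Let $U\in\R^3$, $\ell>0$ and $0<T_-\le T_+$ be arbitrary. There are $\eps_0>0$ and $C>0$ such that the following holds for every $\eps\le\eps_0$, every obstacle satisfying \eqref{thin} and every wall temperature $T_w$. Put $\kappa=\eps^{(3+\gamma)/32}$.
\begin{enumerate}
\item[(i)] Problem \eqref{BE} has a mild solution with
\[
0\le F\le CW_3,\qquad \|F-M\|_{3,1}\le C\kappa,\qquad \lim_{|x|\to\infty}\sup_v\frac{|F-M|}{W_1}=0 .
\]
\item[(ii)] For every $x\in D\cap\cN$, and in particular on $\partial\cO$,
\[
\int_{\R^3}\jv^3|F-F_{\rm fm}|(x,v)\,dv\le C\kappa .
\]
\item[(iii)] For every $A\ge1$ there is $\delta>0$ such that, if $\eps\le\delta$, any mild solution $\tilde F$ with $|\tilde F|\le AW_3$ and $\|\tilde F-M\|_{3,1}\le\delta$ coincides with $F$.
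\end{enumerate}
\end{thm}

For planar flows we exclude two values of the Mach number.

\begin{thm}\label{thm2}
Assume $d=2$, \eqref{kernel} and $|\bar U|\notin\{0,c_s\}$. Then, for arbitrary $0<T_-\le T_+$, all conclusions of Theorem \ref{thm3} hold.
\end{thm}

\subsection{Remarks on the results}
First, the solutions are far from equilibrium. In general $F-M$ is of order one on the wall, and the density, velocity and temperature near the body differ from their values at infinity by amounts that do not vanish with $\eps$. By (ii), the stress and the heat flux on the wall converge uniformly to their free molecular values. This justifies the formulas of free molecular aerodynamics for the full nonlinear equation. The limit is singular, because collisions govern the flow at large distances however small $\eps$ is.

Second, the order of the two norms in $\|\cdot\|_{3,1}$ is essential. At each point within a mean free path of the body, some velocities come straight from the wall, so $\sup_v|F-M|$ is not small there. For each fixed $v$, however, the corresponding points fill a tube of cross-section $O(\eps)$, so a spatial norm taken first is small. Duan and Sakamoto \cite{DS} used this order, with a Besov norm in $x$, to solve the Cauchy problem for all cutoff potentials. In their setting transport is an isometry for each $v$, the collision operator obeys a product rule even for very soft potentials, and an $L^2_v$ bound can be upgraded to a weighted $L^\infty_v$ bound. We use the same three properties with a Lorentz norm in $x$.

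Third, the Mach number enters the far field through Lemma \ref{lem:res}. At low frequency the linearized resolvent is bounded by $|\xi|^{-1}(\lambda+|\xi|)^{-1}$, where $\lambda$ depends on the direction of $\xi$ and vanishes in the directions normal to the wake and to the Mach cone. In three dimensions the bound $|\xi|^{-2}$ is enough. In two dimensions we need the zeros of $\lambda$ to be simple, which fails exactly at Mach numbers $0$ and $1$. We make no claim about these two cases.

Fourth, the theorems have limits. Supersonic flow past a body whose thickness is comparable to the mean free path, or larger, remains open. We do not study dynamical stability, and the exponent in $\kappa$ is not meant to be optimal.

\subsection{Known results}
The exterior problem was solved by Ukai and Asano \cite{UA1,UA2} for a convex obstacle in dimension at least three, for cutoff hard potentials and a small velocity at infinity. They also proved stability. Further results on steady problems are collected in Maslova's monograph \cite{Mas}. Esposito, Guo and Marra \cite{EGM} constructed three-dimensional exterior flows at small Mach and Knudsen numbers and derived the Navier--Stokes limit. Supersonic steady solutions are known in one space dimension and with small amplitude, as weak shock profiles \cite{CN} and as boundary layers \cite{UYY}. Nearly free molecular flows have long been studied formally and numerically; see \cite{Cer,Sone}. To our knowledge, Theorem \ref{thm3} is the first existence theorem for the nonlinear exterior problem without a restriction on the Mach number, and Theorem \ref{thm2} is the first for the nonlinear planar problem with $\bar U\neq0$.

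Besides \cite{DS}, several ideas below come from earlier work. Norms of the type $L^\infty_vH^s_x$ go back to Ukai's theory, as explained in \cite{DS}. Splitting a solution into a damped part and a part with a better source is due to Caflisch \cite{Caf}; see also \cite{GMM}. Smoothing by iterated collisions goes back to Vidav \cite{Vid}. Lemma \ref{lem:inter} is a version of Guo's $L^2$--$L^\infty$ argument \cite{Guo10}, which was applied to large amplitudes in \cite{DHWY}. Lemma \ref{lem:res} is a resolvent form of the spectral picture of \cite{EP}, and we use it as in H\"ormander's $L^p$--$L^q$ multiplier theorem \cite{Hor}. For incompressible fluids, weak $L^3$ is a standard class for exterior flows in three dimensions \cite{KY}, and the role of a nonzero velocity at infinity in the plane is known from \cite{FS}. For recent work on forced Boltzmann solutions in the whole space, see \cite{LLZZ}.

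\subsection{Organization and notation of the paper}
Section \ref{sec:pre} introduces the function spaces and the collision estimates. Section \ref{sec:lin} solves the linearized equation in $\R^d$. Section \ref{sec:ext} constructs the exterior flow, and Section \ref{sec:uni} proves nonnegativity and uniqueness. One lemma is proved in the Appendix. The two theorems are proved together.

Constants $C,c>0$ may depend on $B,U,\ell,T_\pm,\theta$, but never on $\eps$, $\cO$ or $T_w$. We write $\jv=(1+|v|^2)^{1/2}$, $\beta=(3+\gamma)/8$ and $\kappa=\eps^{\beta/4}$, and we always take $\eps\le1/4$. Perturbations defined on $D$ are extended by zero to $\cO$.

\section{Preliminaries}\label{sec:pre}

Let $E_1=L^1(\R^d)$, and let $E_\infty$ be the space of bounded Borel functions with the supremum norm. For $p=3/2$ and $p=3$ let $E_p=L^{p,\infty}(\R^d)$, with the norm $\sup_X|X|^{1/p-1}\int_X|u|$. These norms are translation invariant and satisfy Minkowski's integral inequality. We shall use the weak H\"older and Hausdorff--Young inequalities
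\begin{equation}\label{lorentz}
\|u_1u_2\|_{E_{3/2}}\le C\|u_1\|_{E_3}\|u_2\|_{E_3},\qquad \|\hat u\|_{E_3}\le C\|u\|_{E_{3/2}}.
\end{equation}
The second follows by real interpolation \cite{BL}.

With the auxiliary weight $W_4=w_{3/8}$, define
\[
\|f\|_{p,k}=\sup_v W_k(v)^{-1}\|f(\cdot,v)\|_{E_p},\qquad p\in\{1,\tfrac32,3,\infty\},\quad 1\le k\le4 .
\]
We say that $f$ \emph{vanishes at infinity} if $f(x,v)\to0$ as $|x|\to\infty$, locally uniformly in $v$. When $\|f\|_{\infty,2}<\infty$, this is equivalent to $\sup_v|f|/W_1\to0$.

For a Gaussian $G$ put $K_G^\pm g=Q^+(G,g)+Q^+(g,G)\pm G\,\nu[g]$. We write
\[
\nu=\nu[M],\qquad K=K_M^-,\qquad L=\nu-K,\qquad \cK=K^+_{W_3}.
\]
For $F=M+f$ the equation becomes $\bar v\cdot\nabla_xf+Lf=Q(f,f)$. The positive operator $\cK$ is a majorant:
\begin{equation}\label{major}
|Kg|\le\cK|g|,\qquad |Q^+(f,g)|+|Q^+(g,f)|+|f\,\nu[g]|\le\|f\|_{\infty,3}\,\cK|g| .
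\end{equation}
We also set
\[
\cT g(x,v)=\int_0^\infty e^{-\nu(v)t}g(x-t\bar v,v)\,dt,\qquad \Pi g=\int_{\R^3}(1,v,|v|^2)\,g\,dv .
\]
The conservation laws give $\Pi Lf=\Pi Q(f,f)=0$.

Let $(f,g)_M=\int f\overline g\,M^{-1}dv$ and $|g|_\nu^2=(\nu g,g)_M$. Let $P$ be the orthogonal projection onto the span of $M$, $v_iM$ and $|v|^2M$. The next lemma lists known facts. For (a) see \cite[Lemma 2.5]{AMUXY}, for (b) see \cite{Guo03,Mou}, and (c) follows from \cite[Theorem 9.3]{Rud}.

\begin{lem}\label{lem:known}
\begin{enumerate}
\item[(a)] For $s>-3$, $m\ge0$ and $\vartheta>0$,
\[
\int|v-v_*|^s\langle v_*\rangle^mw_\vartheta(v_*)\,dv_*\sim\jv^s .
\]
In particular $\nu[w_\vartheta]\sim\nu\sim\jv^\gamma$.
\item[(b)] $L$ is symmetric for $(\cdot,\cdot)_M$, $LP=0$, and $(Lg,g)_M\ge c|(I-P)g|_\nu^2$.
\item[(c)] If $\mu$ is a finite measure, $u\in L^\infty(\R^d)$ and $\mu*u=0$, then $\hat u$ is supported in the zero set of $\hat\mu$.
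\end{enumerate}
\end{lem}

\begin{lem}\label{lem:bil}
For all admissible $p$ and $k$,
\[
\|\cT g\|_{p,k}\le\|g/\nu\|_{p,k},\qquad \|Kg/\nu\|_{p,k}\le C\|g\|_{p,k}.
\]
The second bound also holds for $\cK$ if $k\le3$. Moreover
\[
\|Q(f,g)/\nu\|_{p,k}\le C\|f\|_{q,k}\|g\|_{r,k}
\]
for $(p,q,r)=(\frac32,3,3)$, $(3,3,\infty)$, $(3,\infty,3)$ and $(\infty,\infty,\infty)$.
\end{lem}

\begin{proof}
Take the spatial norm under the integrals, using H\"older's inequality in $x$ for the products. Since $W_k(v')W_k(v_*')=W_k(v)W_k(v_*)$, the remaining velocity integrals are at most $C\nu[W_k]W_k\le C\nu W_k$.
\end{proof}

The next lemma shows that velocities close to a plane contribute little to the collision integrals.

\begin{lem}\label{lem:thin}
Let $\se\in\mathbb S^2$, $\alpha>0$ and $E=\{v:|v\cdot\se|\le\alpha\jv\}$. Then
\[
\int_E\jv^3W_3\,dv\le C\alpha,\qquad \cK(\one_EW_3)\le C\alpha^\beta\nu W_3 .
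\]
\end{lem}

\begin{proof}
The first bound is elementary. For the second, write
\[
v',v_*'=\tfrac12(v+v_*)\pm\tfrac12|v-v_*|\sigma,\qquad\sigma\in\mathbb S^2 .
\]
Because $b_0(z)\le C|z|$, the image of $b_0\,d\omega$ under $\omega\mapsto\sigma$ is at most $C\,d\sigma$. The area of a spherical zone is proportional to its height. Hence, for $r>0$,
\begin{equation}\label{zone}
\int_{\mathbb S^2}b_0\,\big(\one_{|v'\cdot\se|\le r}+\one_{|v_*'\cdot\se|\le r}\big)\,d\omega
\le C\min\Big\{1,\frac r{|v-v_*|}\Big\}\le\frac{Cr^\beta}{|v-v_*|^\beta}.
\end{equation}
Since $\langle v'\rangle,\langle v'_*\rangle\le\jv\langle v_*\rangle$, we may take $r=\alpha\jv\langle v_*\rangle$. As $\gamma-\beta>-3$, Lemma \ref{lem:known}(a) bounds the two gain terms by $C\alpha^\beta\nu W_3$. For the last term, H\"older's inequality gives
\[
\nu[\one_EW_3]\le C\Big(\int|v-v_*|^{\frac\gamma{1-\beta}}W_3(v_*)\,dv_*\Big)^{1-\beta}\Big(\int_EW_3\Big)^\beta\le C\alpha^\beta\nu,
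\]
because $\gamma/(1-\beta)>-3$.
\end{proof}

We also need a finite rank approximation, which is proved in the Appendix. We write $\langle g,\psi\rangle=\int g\psi\,dv$.

\begin{lem}\label{lem:split}
Let $G$ be a positive multiple of $w_{\vartheta_0}$, let $\Theta\subset(0,\vartheta_0)$ be finite, and let $\eta>0$. For either sign, $K^\pm_G=K_0+K_1$, where
\[
K_0g=\sum_{i=1}^m\phi_i\langle g,\psi_i\rangle,\qquad\phi_i,\psi_i\in C_c^\infty(\R^3),
\]
and $K_1$ is an integral operator whose kernel satisfies
\[
\int|k_1(v,\tilde v)|\,w_\vartheta(\tilde v)\,d\tilde v\le\eta\,\nu(v)w_\vartheta(v),\qquad v\in\R^3,\ \vartheta\in\Theta .
\]
\end{lem}

\section{Solution for the linearized equation in the whole space}\label{sec:lin}

We regard $\xi\in\R^d$ as a vector of $\R^3$. For $\xi\ne0$ and $\se=\xi/|\xi|$ set
\[
\lambda(\se)=\min\{|U\cdot\se|,\ |U\cdot\se+c_s|,\ |U\cdot\se-c_s|\},\qquad
\mathsf m(\xi)=\frac1{|\xi|\,(\lambda(\se)+|\xi|)} .
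\]

\begin{lem}\label{lem:res}
Let $0<|\xi|\le\Lambda$. Let $g$ and $\Sigma$ be complex functions of $v$, bounded by multiples of $W_4$, with $(i\xi\cdot v+L)g=\Sigma$. Put $|\Sigma|_*=\sup_v|\Sigma|/W_4$. Then
\[
|g|_\nu\le C_\Lambda\,\mathsf m(\xi)\big(|\Pi\Sigma|+|\xi|\,|\Sigma|_*\big).
\]
\end{lem}

\begin{proof}
Write $g=p+r$ with $p=Pg$, and let $|p|$ be the norm of $p$ for $(\cdot,\cdot)_M$. All integrals below converge because $W_4^2/M$ is a decaying Gaussian. Constants may depend on $\Lambda$.

Pair the equation with $g$ and take the real part. By Lemma \ref{lem:known}(b),
\begin{equation}\label{r1}
|r|_\nu^2\le C\big(|\Pi\Sigma|\,|p|+|\Sigma|_*^2\big).
\end{equation}
Next pair it with $q=(v\cdot\se)p$. Multiplication by $v\cdot\se$ is injective on the finite dimensional range of $P$, so $(q,q)_M\ge c|p|^2$ uniformly in $\se$. Also
\[
|(r,Lq)_M|+|((v\cdot\se)r,q)_M|\le C|r|_\nu|p|.
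\]
Therefore
\begin{equation}\label{r2}
|\xi|\,|p|\le C\big(|\Sigma|_*+|r|_\nu\big).
\end{equation}
Finally apply $P$ to the equation. On the range of $P$, the symmetric operator $P(v\cdot\se)P$ is the symbol of the Euler system linearized at $M$. Its eigenvalues are $U\cdot\se$ and $U\cdot\se\pm c_s$. Hence
\begin{equation}\label{r3}
\lambda|p|\le C\big(|\Pi\Sigma|/|\xi|+|r|_\nu\big).
\end{equation}
Add \eqref{r2} and \eqref{r3}, and insert \eqref{r1}. The term $C(|\Pi\Sigma||p|)^{1/2}$ is at most $\frac12|\xi||p|+C|\Pi\Sigma|/|\xi|$, so
\[
(\lambda+|\xi|)\,|p|\le C\big(|\Pi\Sigma|/|\xi|+|\Sigma|_*\big).
\]
This is the desired bound for $p$. By \eqref{r1} we have $|r|_\nu\le C(|p|+|\Sigma|_*)$. Since $|\xi|\mathsf m(\xi)\ge c$, the bound for $r$ follows.
\end{proof}

From now on the hypotheses of Theorem \ref{thm3} or Theorem \ref{thm2} are in force.

\begin{lem}\label{lem:mult}
We have $\mathsf m\in E_{3/2}$ and $|\xi|\mathsf m\in E_3$.
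\end{lem}

\begin{proof}
For $d=3$ use $\mathsf m\le|\xi|^{-2}$. For $d=2$ we have $U\cdot\se=|\bar U|\cos\varphi$ with a polar angle $\varphi$. Since $|\bar U|\notin\{0,c_s\}$, the functions $|\bar U|\cos\varphi$ and $|\bar U|\cos\varphi\pm c_s$ have only simple zeros. Thus $|\{\varphi:\lambda\le\tau\}|\le C\tau$ for all $\tau>0$.

If $|\xi|\mathsf m>s$, then $|\xi|<1/s$ and $\lambda<1/s$. This set has measure at most $Cs^{-3}$. If $\mathsf m>s$, then $|\xi|<s^{-1/2}$ and $\lambda<1/(s|\xi|)$. This set has measure at most
\[
\int_0^{s^{-1/2}}\frac C{s\rho}\,\rho\,d\rho=Cs^{-3/2}.\qedhere
\]
\end{proof}

We measure sources by
\[
\src S=\|S/\nu\|_{3/2,1}+\|S/\nu\|_{3,1}+\|\Pi S\|_{L^1_x}.
\]
Only the conserved moments of $S$ have to be integrable in $x$, and these vanish for the nonlinear term.

\begin{prop}\label{prop:lin}
There is a linear operator $\cG$ with the following properties. Let $k\in\{2,3\}$ and $\src S+\|S/\nu\|_{\infty,k}<\infty$. Then $f=\cG S$ satisfies
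\begin{equation}\label{lin}
f=\cT(Kf+S)
\end{equation}
at every point, and
\[
\|f\|_{3,1}\le C\src S,\qquad \|f\|_{\infty,k}\le C\big(\src S+\|S/\nu\|_{\infty,k}\big).
\]
If $S$ vanishes at infinity, so does $f$. Any other solution $\tilde f$ of \eqref{lin} with $\|\tilde f\|_{3,1}+\|\tilde f\|_{\infty,2}<\infty$ satisfies $\|\tilde f-f\|_{3,1}=0$.
\end{prop}

\begin{proof}
\emph{Step 1: a damped equation.} Split $K=K_0+K_1$ by Lemma \ref{lem:split}, for the weights $W_1,\dots,W_4$ and some $\eta\le1/2$. In every norm $\|\cdot\|_{p,k}$ we have $\|\cT K_1\|\le\eta$ and $\|\cT K_0\|\le C$, with $C$ independent of $\eta$.

Let $\zeta$ be a real Schwartz function with $\int\zeta=1$ and with $\hat\zeta$ supported in the unit ball. Let $J$ be convolution in $x$ with $\Lambda^d\zeta(\Lambda\,\cdot)$. It commutes with $\cT$, $K_0$ and $K_1$. Put
\[
\mathcal A=\cT(K-JK_0)=\cT K_1+(I-J)\cT K_0 .
\]
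The terms of $\mathcal A^2$ that contain $K_1$ have norm at most $C\eta$. The remaining term is $\cT(I-J)^2K_0\cT K_0$, and
\[
K_0\cT K_0g=\sum_{i,j}\phi_j\;\mathsf t_{ji}*\langle g,\psi_i\rangle .
\]
Here $\mathsf t_{ji}$ is the image of the finite measure $\psi_j\phi_i\,e^{-\nu t}\,dv\,dt$ under $(v,t)\mapsto t\bar v$. It is absolutely continuous, so $\|(I-J)\mathsf t_{ji}\|_{L^1}\to0$ as $\Lambda\to\infty$. We fix $\eta$ small and then $\Lambda$ large, so that $\|\mathcal A^2\|\le1/2$ in all our norms.

Define $f_1=(I-\mathcal A)^{-1}\cT S$. Then $\|f_1\|_{p,k}\le C\|S/\nu\|_{p,k}$, and
\[
f_1=\cT(Kf_1+S-S'),\qquad S'=JK_0f_1=\sum_i\phi_is_i,\qquad s_i=J\langle f_1,\psi_i\rangle .
\]
The conservation laws give $\Pi S'=\Pi S-\operatorname{div}_x\Pi(\bar vf_1)$ in the sense of distributions. Both $s=(s_i)$ and $\Pi(\bar vf_1)$ have $E_{3/2}$ norm at most $C\src S$. By \eqref{lorentz} there is a function $H(\xi)$ with
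\begin{equation}\label{Hbound}
|\hat s|\le H,\qquad|\widehat{\Pi S'}|\le C\src S+|\xi|H,\qquad\|H\|_{E_3}\le C\src S .
\end{equation}
Moreover $\hat s$ is supported in $\{|\xi|\le\Lambda\}$.

\emph{Step 2: a finite system.} Let $\cT_1=\sum_{l\ge0}(\cT K_1)^l\cT$. Each term of the series for $\langle\cT_1(\phi_iu),\psi_j\rangle$ is a superposition of translates of $u=u(x)$, and the total masses are summable. Thus
\[
\langle\cT_1(\phi_iu),\psi_j\rangle=\sk_{ji}*u
\]
for a matrix $\sk$ of finite measures. Also $\cT_1(\phi_ie^{ix\cdot\xi})=e^{ix\cdot\xi}\Phi_i(\xi,v)$, where
\[
|\Phi_i|\le CW_4,\qquad(i\xi\cdot v+\nu-K_1)\Phi_i=\phi_i,\qquad\langle\Phi_i,\psi_j\rangle=\hat\sk_{ji}(\xi).
\]
Suppose that $y,\sigma\in\mathbb C^m$ satisfy $y=\hat\sk(\xi)(y+\sigma)$. Then $g=\sum_i(y_i+\sigma_i)\Phi_i$ has $\langle g,\psi_j\rangle=y_j$, and hence solves $(i\xi\cdot v+L)g=\sum_i\sigma_i\phi_i$. Lemma \ref{lem:res} gives
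\begin{equation}\label{ybound}
|y|\le C\,\mathsf m(\xi)\Big(\Big|\Pi\sum_i\sigma_i\phi_i\Big|+|\xi||\sigma|\Big),\qquad0<|\xi|\le\Lambda .
\end{equation}
The lemma applies on every bounded frequency range. Taking $\sigma=0$, we see that $I-\hat\sk(\xi)$ is invertible for all $\xi\ne0$.

\emph{Step 3: existence.} Define $\hat u=(I-\hat\sk)^{-1}\hat\sk\,\hat s$. By \eqref{Hbound} and \eqref{ybound},
\[
|\hat u|\le C\,\one_{|\xi|\le\Lambda}\big(\mathsf m\src S+|\xi|\mathsf mH\big).
\]
Lemma \ref{lem:mult} and \eqref{lorentz} yield $\|\hat u\|_{E_{3/2}}\le C\src S$. Because $\hat u$ and $\hat s$ have bounded support, they are integrable. Therefore $u$ and $s$ are continuous and tend to zero at infinity, and their norms in $E_3\cap E_\infty$ are at most $C\src S$. They are real, and $u=\sk*(u+s)$.

Put $f_2=\cT_1\sum_i\phi_i(u_i+s_i)$. Then $\langle f_2,\psi_j\rangle=u_j$, so that $f_2=\cT(Kf_2+S')$. Furthermore $\|f_2\|_{3,1}+\|f_2\|_{\infty,3}\le C\src S$. The function $\cG S=f_1+f_2$ solves \eqref{lin} and has the stated bounds. Vanishing at infinity is preserved by $\cT$, $J$, $K_0$, $K_1$ and by limits in $\|\cdot\|_{\infty,k}$, which proves the assertion about it.

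\emph{Step 4: uniqueness.} The difference $g=\tilde f-f$ satisfies $g=\cT_1K_0g$. Hence the bounded vector $u=(\langle g,\psi_j\rangle)_j$ solves $u=\sk*u$. Let $\mu$ be the determinant of $\delta_0I-\sk$ in the convolution algebra. Then $\mu*u=0$, and $\hat\mu(\xi)\neq0$ for $\xi\ne0$. By Lemma \ref{lem:known}(c), $u$ is a polynomial. Since $u\in E_3$, it vanishes almost everywhere. Finally $\|g\|_{3,1}\le C\|u\|_{E_3}=0$.
\end{proof}

\section{Solution for the exterior problem}\label{sec:ext}

We shall write $F=M+a_1+a_2+h$. The function $a_1$ describes molecules leaving the wall, $a_2$ accounts for collisions in the near zone, and $h$ is the far field. Only $h$ is uniformly small.

By convexity, $\bar v\cdot n(x_b)>0$ on $\cB$. For $x\in\partial\cO$, the pair $(x,v)$ belongs to $\cB$ exactly when $\bar v\cdot n>0$, and then $t_b=0$. Our first approximation to $a_1$ is
\[
a^\circ=\one_\cB\,e^{-\nu t_b}\big(M_wj[M]-M\big)(x_b,v).
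\]
Clearly $M+a^\circ\ge M\one_{\cB^c}$. Each $x\in D$ is separated from $\cO$ by a hyperplane. Hence $(x,v)\notin\cB$ for all $v$ in a half-space bounded by a plane through the origin. Since $M\ge c$ on the unit ball, there is $c_0\in(0,1/4]$ with
\begin{equation}\label{lower}
\nu[M+a^\circ]\ge4c_0\nu\qquad\text{on }D\times\R^3 .
\end{equation}
For $x\in D$ define the majorants
\[
\Xi=\one_\cB\,e^{-\nu t_b/4},\qquad\Psi=\int_0^\infty\nu e^{-c_0\nu t}\,\one_\cN(x-t\bar v)\,dt .
\]
Both are bounded and vanish at infinity. Let $E^\circ=\{v:|v_1|\le\eps^{1/4}\jv\}$.

\begin{lem}\label{lem:maj}
The following estimates hold:
\begin{align}
&\Psi\le C(\kappa+\one_{E^\circ}),\qquad\cK(\Psi W_3)\le C\kappa\nu W_3,\qquad j[\Psi W_3]\le C\kappa,\label{m1}\\
&\cK(\Xi W_3)\le C(\kappa+\one_\cN)\,\nu W_3,\label{m2}\\
&\|(\Xi+\Psi+\one_\cO)W_2\|_{p,1}\le C\kappa,\qquad p=1,\tfrac32,3.\label{m3}
\end{align}
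\end{lem}

\begin{proof}
A trajectory spends a time at most $2\sqrt\eps/|v_\perp|$ in $\cN$. Since $\nu\le C\jv$,
\begin{equation}\label{time}
\nu\cdot2\sqrt\eps/|v_\perp|\le C\eps^{1/4}\le C\kappa\qquad\text{for }v\notin E^\circ .
\end{equation}
This gives the first bound in \eqref{m1}. The other two follow from Lemma \ref{lem:thin}.

For \eqref{m2}, let $x\notin\cN$ and suppose that $x-t\bar v\in\cO$ with $t>0$. If $|x_\perp|>\sqrt\eps$, choose a unit vector $\se$ in the $(x_1,x_2)$-plane orthogonal to $x_\perp$. Then $t|v\cdot\se|\le\eps$ and $t|v|\ge\sqrt\eps/2$. Otherwise $d=3$ and $|x_3|>\ell+1$, and we take $\se=(1,0,0)$. Then $t|v\cdot\se|\le2\sqrt\eps$ and $t|v|\ge1$. In both cases $|v\cdot\se|\le2\sqrt\eps|v|$, with $\se$ depending only on $x$. So Lemma \ref{lem:thin} applies. For $x\in\cN$ use Lemma \ref{lem:bil}.

Finally, $\|\Psi(\cdot,v)\|_{L^1}\le C|\cN|\le C\eps$ and $|\cO|\le C\eps$. Every orthogonal projection of $\cO$ onto a hyperplane has measure at most $C\eps$. Integrating along the lines parallel to $\bar v$ gives $\|\Xi(\cdot,v)\|_{L^1}\le C\eps|\bar v|/\nu$. The factor $|\bar v|/\nu$ is absorbed by $W_2/W_1$. Interpolation with the uniform bound yields \eqref{m3}, since $\eps^{1/3}\le\kappa$.
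\end{proof}

Given $(a_1,a_2,h)$, put $a=a_1+a_2$, $f=a+h$, $F=M+f$, and
\begin{align*}
Z&=Ka+Q^+(a,f)+Q^+(h,a)-h\,\nu[a],\\
\tilde\nu&=\nu+\nu[h]+\one_{\cN^c}\,\nu[a].
\end{align*}
We define a new triple by
\begin{align}
h^{\rm new}&=\cG\big(Q(h,h)+\one_{\cN^c}Z\big),\label{map1}\\
a_1^{\rm new}&=\one_\cB\exp\Big(-\int_0^{t_b}\tilde\nu(x-s\bar v,v)\,ds\Big)\big(M_wj[F]-M-h\big)(x_b,v),\label{map2}\\
a_2^{\rm new}&=\int_0^{t_b}\exp\Big(-\int_0^t\nu[F](x-s\bar v,v)\,ds\Big)\big(\one_\cN(Z-a_1\nu[a])\big)(x-t\bar v,v)\,dt .\label{map3}
\end{align}
The function $h$ is defined on $\R^d\times\R^3$, while $a_1$ and $a_2$ are defined on $D\times\R^3$.

A fixed point is a mild solution. Indeed, along segments in $D$ it satisfies
\[
\bar v\cdot\nabla_xh+Lh=Q(h,h)+\one_{\cN^c}Z,\qquad\bar v\cdot\nabla_xa+\nu[F]a=\one_\cN Z .
\]
Expanding the definitions gives $Z-\nu[F]a=Q(f,f)-Q(h,h)-La$. The sum of the two equations is therefore $\bar v\cdot\nabla_xf+Lf=Q(f,f)$. For outgoing velocities on $\partial\cO$ we have $a_2=0$ and $M+a_1+h=M_wj[F]$, which is the boundary condition.

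Let $\|a_1\|_\Xi$ be the least constant $\alpha$ with $|a_1|\le\alpha\,\Xi W_3$ everywhere, and define $\|a_2\|_\Psi$ in the same way. Put $\|h\|_Y=\|h\|_{3,1}+\|h\|_{\infty,3}$. Note that $\|a^\circ\|_\Xi\le C$.

\begin{prop}\label{prop:fix}
There are constants $A_0,A_1,A_2$ such that, for small $\eps$, the map \eqref{map1}--\eqref{map3} has a fixed point in the set $\mathbb B$ of Borel triples with
\[
\|h\|_Y\le A_0\kappa,\qquad\|a_1-a^\circ\|_\Xi\le A_1\kappa,\qquad\|a_2\|_\Psi\le A_2,
\]
and with $h$ vanishing at infinity. On $\mathbb B$ one has $\nu[F]\ge2c_0\nu$.
\end{prop}

\begin{proof}
We choose $A_2$, then $A_0$, then $A_1$, and finally $\eps$. We always require $(A_0+A_1)\kappa\le1$. Constants $C$ do not depend on the $A_i$, and constants $C_*$ may depend on $A_2$ only.

\emph{Step 1: the map preserves $\mathbb B$.} Expand $Z$ in $a_1,a_2,h$. Every term contains a factor $a_1$ or $a_2$ under a velocity integral, so \eqref{major} gives
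\begin{equation}\label{Z1}
|Z|\le C_*\,\cK\big((\Xi+\Psi)W_3\big).
\end{equation}
In $Z-a_1\nu[a]$, the function $a_2$ appears only under velocity integrals. By \eqref{major} and \eqref{m1}, each term containing it is at most $C_*\kappa\nu W_3$. Thus
\begin{equation}\label{Z2}
|Z-a_1\nu[a]|\le(C+C_*\kappa)\,\nu W_3 .
\end{equation}
Next we use $|\nu[g]|\le\cK|g|/W_3$ and $j[a_1]=0$. Lemma \ref{lem:maj} gives
\begin{equation}\label{coef}
\frac{|\tilde\nu-\nu|}\nu+|j[F]-j[M]|\le C(1+A_0+A_2)\kappa,
\end{equation}
and also $|\nu[F]-\nu[M+a^\circ]|\le C(A_0+A_1+A_2)\kappa\nu$. For small $\eps$, these bounds and \eqref{lower} imply
\[
\tilde\nu\ge\nu/2,\qquad\nu[F]\ge2c_0\nu .
\]
We shall also use that, for two functions $r_1,r_2\ge2c\nu$ on $[0,t]$,
\begin{equation}\label{exp}
\big|e^{-\int_0^tr_1}-e^{-\int_0^tr_2}\big|\le t\,e^{-2c\nu t}\sup|r_1-r_2|\le\frac{\sup|r_1-r_2|}{c\nu}\,e^{-c\nu t}.
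\end{equation}

By \eqref{Z2}, $\|a_2^{\rm new}\|_\Psi\le C+C_*\kappa$. This is at most $A_2$ if $A_2$ is large and $\eps$ is small.

By \eqref{Z1} and Lemmas \ref{lem:bil} and \ref{lem:maj}, the function $\one_{\cN^c}Z/\nu$ has norm at most $C_*\kappa$ in $\|\cdot\|_{\infty,3}$ and in $\|\cdot\|_{p,1}$ for $p=1,\frac32,3$. The case $p=1$ controls the $L^1_x$ norm of the moments of $\one_{\cN^c}Z$. Since $\Pi Q(h,h)=0$, Lemma \ref{lem:bil} and Proposition \ref{prop:lin} yield
\[
\|h^{\rm new}\|_Y\le C(A_0\kappa)^2+C_*\kappa\le A_0\kappa
\]
if $A_0=2C_*$ and $\eps$ is small. The source in \eqref{map1} vanishes at infinity, and so does $h^{\rm new}$.

Lastly, \eqref{coef} and \eqref{exp} with $c=1/4$ give $\|a_1^{\rm new}-a^\circ\|_\Xi\le C(1+A_0+A_2)\kappa$. This determines $A_1$.

\emph{Step 2: contraction.} From here on $C$ may depend on the $A_i$. Let $\Delta$ denote the difference between two elements of $\mathbb B$, and put
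\[
X_0=\|\Delta h\|_Y,\qquad X_1=\|\Delta a_1\|_\Xi,\qquad X_2=\|\Delta a_2\|_\Psi,\qquad X=X_0+X_1+X_2 .
\]
The difference of a bilinear term is a sum of two terms, each with $\Delta$ on one factor. The arguments for \eqref{Z1}--\eqref{coef} therefore give
\begin{align*}
|\Delta Z|&\le CX\,\cK\big((\Xi+\Psi)W_3\big),\\
|\Delta\tilde\nu|/\nu+|\Delta j[F]|&\le C(X_0+\kappa X),\\
\frac{|\Delta(Z-a_1\nu[a])|}{\nu W_3}+\frac{|\Delta\nu[F]|}\nu&\le C(X_0+X_1+\kappa X).
\end{align*}
In addition $\Pi\Delta Q(h,h)=0$, and
\[
\src{\Delta Q(h,h)}+\|\Delta Q(h,h)/\nu\|_{\infty,3}\le C\kappa X_0 .
\]
Use Proposition \ref{prop:lin} in \eqref{map1}. Use \eqref{exp} in \eqref{map2} and \eqref{map3}, with $c=1/4$ and $c=c_0$ respectively. We obtain
\[
X_0^{\rm new}\le C\kappa X,\qquad X_1^{\rm new}\le C(X_0+\kappa X),\qquad X_2^{\rm new}\le C(X_0+X_1+\kappa X).
\]
Apart from the terms containing $\kappa$, this system is strictly triangular. Choose $\sigma>0$ small, and then $\eps$ small. The map is then a contraction for the distance $X_0+\sigma X_1+\sigma^2X_2$, in which $\mathbb B$ is complete.
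\end{proof}

\section{Nonnegativity and uniqueness}\label{sec:uni}

Both properties follow from one estimate, which recovers the supremum norm from the weak $L^3$ norm.

\begin{lem}\label{lem:inter}
For every $A\ge1$ there are $R$ and $C_A$, independent of $\eps$, with the following property. Let $g\ge0$ be a Borel function on $D\times\R^3$ with $\|g\|_{\infty,2}<\infty$, and suppose that
\begin{equation}\label{subsol}
g(x,v)\le A\int_0^\infty e^{-\nu t/A}(\cK g)(x-t\bar v,v)\,dt+A\,\one_\cB W_3\sup_{\partial\cO}j[g]
\end{equation}
on $D\times\R^3$. Then $\|g\|_{\infty,2}\le C_A\|\one_{|v|\le R}\,g\|_{3,1}$.
\end{lem}

\begin{proof}
Put $H=\|g\|_{\infty,2}$ and $\mathsf j=\sup j[g]$. Apply Lemma \ref{lem:split} to $\cK$, with the weight $W_2$ and some $\eta\le1$. Let $\cK_0$ be the operator whose kernel is the absolute value of the finite rank kernel. That kernel is bounded and supported in $\{|v|,|\tilde v|\le R\}$ for some $R=R(\eta)$. We have
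\[
\cK g\le\cK_0g+\eta H\nu W_2,\qquad\cK_0W_2\le C\nu W_2 .
\]
In this proof $C$ may depend on $A$ but not on $\eta$.

Let $u=\int_{|v|\le R}g\,dv$. By \eqref{subsol},
\begin{equation}\label{g0}
g\le g_0+C(\eta H+\mathsf j\one_\cB)W_2,\qquad g_0=C_\eta\one_{|v|\le R}\int_0^\infty e^{-c_\eta t}u(x-t\bar v)\,dt .
\end{equation}
The integral $\int g_0\,dv$ is the convolution of $u$ with an $L^1$ function. Split that function into a bounded compactly supported part and a part of small $L^1$ norm. For every $\eta'>0$ we get
\begin{equation}\label{avg}
\sup_x\int g_0\,dv\le\eta'H+C_{\eta,\eta'}\|u\|_{E_3}.
\end{equation}
We choose $\eta'$ so small that its products with the $\eta$-dependent constants below are at most $\eta$.

Incoming velocities do not belong to $\cB$. Thus \eqref{g0} and \eqref{avg} give
\[
\mathsf j\le C\eta H+C_\eta\|u\|_{E_3}.
\]
Applying $\cK_0$ to \eqref{g0} and using \eqref{avg} once more, we find
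\[
\cK g\le\big(C\eta H+C_\eta\|u\|_{E_3}\big)\nu W_2 .
\]
Insert these two bounds into \eqref{subsol}. The result is $H\le C\eta H+C_\eta\|u\|_{E_3}$. Now fix $\eta$ small, and note that $\|u\|_{E_3}\le C\|\one_{|v|\le R}g\|_{3,1}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm3} and \ref{thm2}]
Let $F=M+f$ be the mild solution given by Proposition \ref{prop:fix}. Then $|F|\le CW_3$, and $f$ vanishes at infinity. By \eqref{m3}, $\|f\|_{3,1}\le C\kappa$. Fix $A$ so large that
\[
|F|\le AW_3,\qquad M_w\le AW_3,\qquad\nu[F]\ge\nu/A .
\]

\emph{Proof of} (i). It remains to show that $g=\max\{-F,0\}$ is zero. We have
\[
\bar v\cdot\nabla_xF+\nu[F]F=Q^+(F,F)\ge-A\,\cK g,
\]
and $F\ge-M_wj[g]$ for outgoing velocities on the wall. Integration along backward rays shows that $g$ satisfies \eqref{subsol}.

For $|v|\le R$, the function $g(\cdot,v)$ vanishes outside the set $\{|f(\cdot,v)|\ge M(v)\}$. This set has measure at most $C_R\|f\|_{3,1}^3$. Lemma \ref{lem:inter} therefore gives
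\[
\|g\|_{\infty,2}\le C\|f\|_{3,1}\|g\|_{\infty,2}\le C\kappa\|g\|_{\infty,2}.
\]
Hence $g=0$ for small $\eps$.

\emph{Proof of} (ii). We have
\[
|M+a^\circ-F_{\rm fm}|\le C\one_\cB\min\{1,\nu t_b\}W_3 .
\]
For $x\in\cN$ and $(x,v)\in\cB$ one has $t_b\le2\sqrt\eps/|v_\perp|$. By \eqref{time}, \eqref{m1} and the definition of $\mathbb B$,
\[
|F-F_{\rm fm}|\le C(\kappa+\one_{E^\circ})W_3\qquad\text{for }x\in D\cap\cN .
\]
The first bound of Lemma \ref{lem:thin} gives (ii).

\emph{Proof of} (iii). Increase $A$ if necessary, so that $|\tilde F|\le AW_3$ too. Constants may now depend on $A$. Put $\tilde f=\tilde F-M$ and $g=F-\tilde F$. Then
\[
\bar v\cdot\nabla_xg+\nu[F]g=Q^+(F,g)+Q^+(g,\tilde F)-\tilde F\,\nu[g],
\]
and $g$ satisfies the boundary condition in \eqref{BE}. Thus $|g|$ satisfies \eqref{subsol}, and
\begin{equation}\label{u1}
\|g\|_{\infty,2}\le C\|g\|_{3,1}.
\end{equation}

On the other hand, $\bar v\cdot\nabla_xg+Lg=S$ in $D$, where
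\[
S=Q(f,f)-Q(\tilde f,\tilde f)=Q(f,g)+Q(g,\tilde f).
\]
Since $\Pi S=0$, Lemma \ref{lem:bil} and \eqref{u1} give $\src S\le C(\kappa+\delta)\|g\|_{3,1}$.

Extend $g$ and $S$ by zero, and set $r=g-\cT(Kg+S)$ on $\R^d\times\R^3$. Then $|r|\le C\|g\|_{\infty,2}W_2$. For $x\in D$, Duhamel's formula shows that $r=0$ off $\cB$ and that $r=e^{-\nu t_b}r(x_b,v)$ on $\cB$. Hence
\[
|r|\le C\|g\|_{\infty,2}(\Xi+\one_\cO)W_2 .
\]
By \eqref{m3}, Lemma \ref{lem:bil} and \eqref{u1},
\[
\|r\|_{3,1}+\src{Kr}\le C\kappa\|g\|_{3,1}.
\]
The function $g-r$ solves \eqref{lin} with the source $Kr+S$. The uniqueness statement and the estimate of Proposition \ref{prop:lin} now yield
\[
\|g\|_{3,1}\le C(\kappa+\delta)\|g\|_{3,1}.
\]
If $\eps\le\delta$ and $\delta$ is small, then $\|g\|_{3,1}=0$. By \eqref{u1}, $g=0$ everywhere.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:split}]
Let $w=w_\vartheta$ with $\vartheta\in\Theta$. Put $z=v_*-v$, $\pi_1=(z\cdot\omega)\omega$ and $\pi_2=z-\pi_1$. Then $v'=v+\pi_1$ and $v_*'=v+\pi_2$, and $B$ depends only on $(z,\omega)$.

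Each of the three terms of $K_G^\pm g$ has the form
\[
\pm\iint B\,G(v+\pi')\,g(v+\pi)\,dz\,d\omega,\qquad(\pi,\pi')\in\{(\pi_1,\pi_2),(\pi_2,\pi_1),(z,0)\}.
\]
By Carleman's representation, the preimage under $\pi$ of a null set is null. Hence $K_G^\pm$ has an integral kernel $k(v,\tilde v)$.

Since $|\pi|^2+|\pi'|^2=|z|^2$, the function $B\,G(v+\pi')w(v+\pi)$ is bounded by $C|z|^\gamma e^{-c|z|^2}$, locally uniformly in $v$. By dominated convergence it depends continuously on $v$ in $L^1(dz\,d\omega)$. Taking images under $\pi$ does not increase $L^1$ norms, and translations are continuous in $L^1$. It follows that
\begin{equation}\label{cont}
v\mapsto k(v,\cdot)\,w\quad\text{is continuous from }\R^3\text{ to }L^1(\R^3).
\end{equation}

Next we treat large velocities. The function $\chi=G/w$ is a decaying Gaussian, and
\[
\int|k(v,\tilde v)|w(\tilde v)\,d\tilde v\le w(v)\iint B\,w(v_*)\big(\chi(v')+\chi(v_*')+\chi(v)\big)\,d\omega dv_* .
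\]
Given $\eta'>0$, choose $r$ with $\chi\le\eta'$ outside the ball of radius $r$ about the origin. This ball lies in the slab $\{|v_1|\le r\}$. By \eqref{zone} and Lemma \ref{lem:known}(a), the right side is at most $C(\eta'+r^\beta\jv^{-\beta})\nu w$ for $|v|>r$. Hence there is $R$ such that
\[
\int|k(v,\tilde v)|w(\tilde v)\,d\tilde v\le\tfrac12\eta\,\nu(v)w(v),\qquad|v|\ge R,\ \vartheta\in\Theta .
\]

Finally choose finitely many nonnegative $\phi_i\in C_c^\infty$, supported in small balls contained in $\{|v|\le R+1\}$, with $\sum\phi_i\le1$ everywhere and $\sum\phi_i=1$ on $\{|v|\le R\}$. The functions $\nu w_\vartheta$ have a positive lower bound on $\{|v|\le R+1\}$. Apply \eqref{cont} with the largest of the weights. If the balls are small enough, there are $\psi_i\in C_c^\infty$ such that
\[
\int|k(v,\tilde v)-\psi_i(\tilde v)|\,w(\tilde v)\,d\tilde v\le\tfrac12\eta\,\nu(v)w(v),\qquad v\in\operatorname{supp}\phi_i,\ \vartheta\in\Theta .
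\]
The kernel
\[
k_1=k-\sum_i\phi_i\otimes\psi_i=\Big(1-\sum_i\phi_i\Big)k+\sum_i\phi_i\,(k-\psi_i)
\]
has the required bound.
\end{proof}

\end{document}
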